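\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Hm}{\mathsf{H}}
\newcommand{\Pers}{\mathsf{Pers}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Fbb}{\mathbb{F}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\low}{low}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Zigzag Persistence Below Matrix Multiplication Time}
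\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a zigzag filtration made of $m$ insertions and deletions of simplices, in which no complex has more than $n$ simplices. The best known bounds for computing its barcode are $O(mn^2)$ and matrix multiplication time $m^{\omega+o(1)}$, where $\omega\le 9/4$. We give a randomized algorithm that computes the whole barcode in time $\Ot(\min\{m^{2.172},\,mn^{1.190}\})$, with no assumption on the dimension or the geometry of the complexes. For every possible value $\omega>2$, a Las Vegas version has exponent strictly below $\omega$. To our knowledge, this is new even for standard persistence. A deterministic version runs in time $O(mn^{\omega-1+\eps})$. The algorithm applies the conversion of Dey and Hou to pieces of the filtration. Once the barcodes of two adjacent pieces are known, the bars crossing between them are the pivots of a matrix of order at most $n$ that is described by a sparse linear system, and we find these pivots without writing the matrix down.
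\end{abstract}

\section{Introduction}

Persistent homology~\cite{ELZ} records the lifetimes of homology classes in a growing simplicial complex. Zigzag persistence~\cite{CdS} does the same for a complex that may also lose simplices. Two parameters measure the size of such an input: the number $m$ of insertions and deletions, and the largest number $n$ of simplices present at one time. Deletions often serve to keep the complex small, so $n$ can be far below $m$. In the oscillating Rips filtrations tested in~\cite{DH}, for instance, $m$ exceeds five million while $n$ is about ten thousand.

Dey and Hou~\cite{DH} showed that a zigzag barcode can be computed in time $T(m)+O(m)$, where $T(m)$ is the cost of standard persistence on $m$ cells. With the fastest known algorithms~\cite{MMS,MS}, this is matrix multiplication time. The bound leaves two features of the input unused. It does not depend on $n$, so for long filtrations it is worse than the older $O(mn^2)$ bound~\cite{CdSM}. It also treats the boundary matrix as dense, although this matrix has only $O(\log n)$ nonzero entries per column. We present an algorithm, \textsc{SparseZigzag}, that uses both features. Its running times, proved in Theorem~\ref{thm:main}, are listed below. Logarithmic factors and an arbitrarily small $\eps$ in the exponents are omitted.

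\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
\toprule
 & in terms of $m$ & in terms of $m$ and $n$\\
\midrule
Earlier work & $m^{\omega}\le m^{2.25}$ \cite{MMS,DH} & $mn^2$ \cite{CdSM}\\
Deterministic & $m^\omega$ & $mn^{\omega-1}\le mn^{1.25}$\\
Las Vegas & $m^{\omega-(\omega-2)^2/(\omega-1)}\le m^{2.2}$ & $mn^{\omega-1-(\omega-2)^2/(2\omega-3)}\le mn^{1.209}$\\
Monte Carlo & $m^{2.172}$ & $mn^{1.190}$\\
\bottomrule
\end{tabular}
\end{center}

The numerical values rely on recent preprints on matrix multiplication~\cite{OAI,Uz,ABZ}, whereas the formulas in $\omega$ do not. In particular, unless $\omega=2$, computing the barcode of a simplicial filtration is polynomially cheaper than multiplying two $m\times m$ matrices.

The algorithm has three ingredients. The first is a method for finding the pivots of a matrix given as $CM^{-1}B$, with $B$, $C$ and $M$ sparse. It processes the columns in batches. For each batch it replaces elimination against the earlier columns by a fresh sparse linear system, so that fill-in never accumulates. Combined with the conversion of~\cite{DH}, this already yields the bounds in terms of $m$. The second ingredient merges two adjacent pieces of a zigzag filtration. We show that their \emph{barcodes alone} tell us how to write down a matrix $CM^{-1}B$ of order at most $n$ whose pivots are the bars crossing from one piece to the other. The third is a sweep that joins long pieces by dense linear algebra on $n\times n$ matrices, and does so rarely enough for the cost to be amortized.

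\subsection{Related works}

Carlsson and de Silva~\cite{CdS} introduced zigzag persistence. They also showed that the bars containing a given index are determined by two flags of subspaces at that index, one coming from each side. Proposition~\ref{prop:flags} is their localization principle in the form we need. Incremental algorithms for zigzag filtrations were given by Carlsson, de Silva and Morozov~\cite{CdSM} and by Maria and Oudot~\cite{MO}. Carlsson, Dwaraknath and Nelson~\cite{CDN} use divide and conquer on zigzag modules given by explicit matrices. Matrix multiplication time was first reached by Milosavljevi\'c, Morozov and Skraba~\cite{MMS}. Morozov and Skraba~\cite{MS} later obtained standard representatives within the same bound, which is still the one quoted in the survey~\cite{BBS}. Dey, Hou and Morozov~\cite{DHM} recover zigzag representatives from a standard persistence computation, and the cycles in Proposition~\ref{prop:basis} are of this kind. Better bounds are known for special inputs, such as graphs~\cite{DHgraph} and complexes with small separators~\cite{KSS}.

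Sparse linear algebra in the style of Wiedemann~\cite{Wie} was brought to persistence by Chen and Kerber~\cite{ChK}; see also Casacuberta and Kyng~\cite{CaK}. Their algorithms are output-sensitive. They pay for rank computations bar by bar, so their bounds are at least cubic when $\Theta(m)$ bars are requested. Our main algebraic tool is the block Krylov factorization of Eberly et al.~\cite{EGGSV}, who used it to invert sparse matrices with exponent $3-1/(\omega-1)$. This is also our Las Vegas exponent in terms of $m$. Casacuberta and Kyng~\cite{CaK} combined that factorization with rectangular matrix multiplication. In computer algebra, the set of pivots is known as the rank profile matrix~\cite{DPS}. The idea of locating independent rows by binary search on random combinations appears in the work of Storjohann and Yang~\cite{SY}; we run many such searches at once.

\section{Preliminaries}

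\paragraph{Matrix multiplication.}
We work on a word RAM. The notation $\Ot$ hides factors polylogarithmic in $m$, and $\eps>0$ is an arbitrarily small constant. Matrices and homology are over $\Zbb_2$. Randomized steps use an extension field $\Fbb$ of $\Zbb_2$ whose size is a sufficiently large polynomial in $m$, so an operation in $\Fbb$ costs $\Ot(1)$. \emph{With high probability} means with failure probability at most $m^{-\kappa}$, where the constant $\kappa$ can be made as large as we wish by enlarging $\Fbb$.

Let $\omega(a,b,c)$ be the exponent of multiplying an $n^a\times n^b$ matrix by an $n^b\times n^c$ matrix in characteristic two, and let $\omega=\omega(1,1,1)$. This function is symmetric, monotone and homogeneous. The next bound is used only for numerical values. It extends the bound $\omega\le 9/4$ of~\cite{OAI}. It is due to Uzna\'nski~\cite{Uz} in characteristic zero, and it is the case $(a,b,c)=(1,\tau,\tau)$ of~\cite[Theorem~1.2]{ABZ}, which holds over every field.

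\begin{theorem}[\cite{Uz,ABZ}]\label{thm:rect}
For $0<\tau\le 1$, we have $\omega(\tau,\tau,1)\le 1+\tau+\tau^2/4$.
\end{theorem}

\paragraph{Zigzag filtration and barcode.}
A \emph{filtration} is a sequence of simplicial complexes
\[
\Fcal:\ \varnothing=K_0\leftrightarrow K_1\leftrightarrow\cdots\leftrightarrow K_m=\varnothing,
\]
where \emph{operation} $i$ turns $K_i$ into $K_{i+1}$ by inserting or deleting one simplex, given by its vertices. We let $n$ be any integer with $\max_i|K_i|\le n\le m$. A simplex with $d$ vertices has $2^d-1$ faces, so $d\le\log_2(n+1)$. A standard filtration fits this form after we append the deletion of all its simplices.

Write $\Hm$ for the direct sum of the homology groups in all dimensions. The module $\Hm(K_0)\leftrightarrow\cdots\leftrightarrow\Hm(K_m)$ is a direct sum of interval modules. The intervals, or \emph{bars}, are uniquely determined and form the barcode $\Pers_*(\Fcal)$~\cite{CdS}. The bar $[b,d]$ has \emph{creator} $b-1$ and \emph{destroyer} $d$. Every operation is the creator or the destroyer of exactly one bar. A bar has dimension $q$ if its creator inserts a $q$-simplex or deletes a $(q+1)$-simplex. Computing the barcode thus means computing a perfect matching of the operations.

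For $a<c$, the \emph{window} $\Fcal[a,c]$ is the filtration that builds $K_a$ by \emph{opening} insertions, performs operations $a,\dots,c-1$, and then removes $K_c$ by \emph{closing} deletions. Opening insertions are sorted by dimension and then lexicographically, and closing deletions follow the reverse rule. The window has length at most $c-a+2n$. We number it so that $K_a,\dots,K_c$ keep their indices. We often use the following consequence of uniqueness: if two filtrations agree on a range of indices, then their bars have the same nonempty intersections with that range.

\paragraph{Pivots.}
For a nonzero vector $v$ with ordered coordinates, $\low(v)$ is its last nonzero position. For a subspace $\Scal$, the set $\low(\Scal)=\{\low(v): 0\ne v\in\Scal\}$ has $\dim\Scal$ elements. Let $\Scal_j$ be the span of the first $j$ columns of a matrix $A$. We call $(i,j)$ a \emph{pivot} of $A$ if $\low(\Scal_j)\setminus\low(\Scal_{j-1})=\{i\}$. These are the pairs found by the usual column reduction. We write $A[R,P]$ for the submatrix with rows $R$ and columns $P$, and a colon stands for all rows or all columns. The following facts are standard; see~\cite{DPS} for the last one.

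\begin{fact}\label{fact:piv}
Let $R$ and $P$ be the sets of pivot rows and pivot columns of $A$.
\begin{enumerate}
\item[(i)] A column is in $P$ iff it is not spanned by the earlier columns. A row is in $R$ iff it is not spanned by the later rows. The matrix $A[R,P]$ is invertible, and $A[R,:]$ has the same pivots as $A$.
\item[(ii)] Pivots are unchanged by field extension, and by multiplication on either side with an invertible upper triangular matrix.
\item[(iii)] The pivots in the last $k$ rows of $A$ are the pivots of the submatrix formed by these rows.
\item[(iv)] The pivots of an $h\times s$ matrix with $s\le h$ can be found with $O(hs^{\omega-1+\eps})$ field operations. If $A$ is invertible of order $h$, then $O(h^{\omega+\eps})$ operations also give an invertible upper triangular $U$ such that the columns of $AU$ have distinct values of $\low$.
\end{enumerate}
\end{fact}

\paragraph{The conversion of Dey and Hou.}
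Let $\Gcal$ be a filtration. Each insertion of a simplex is regarded as creating a new \emph{cell}, whose boundary $\partial$ is the sum of the current copies of its facets. Each cell is then inserted once and deleted once. Its proper faces are inserted before it and deleted after it. Let $\prec$ be the following order on the operations:
\[
\text{the insertions from first to last, followed by the deletions from last to first.}
\]
A vector indexed by the operations is a pair $(x,y)$ of chains of cells, where $x$ holds the coordinates at the insertions and $y$ those at the deletions. Define the matrix $D(\Gcal)$, with rows and columns ordered by $\prec$, by
\begin{equation}\label{eq:D}
D(\Gcal)\,(x,y)=(\partial x+y,\ \partial y).
\end{equation}
It is strictly upper triangular, its square is zero, and it has $O(\log n)$ nonzero entries per column. It is the boundary matrix of the coned filtration of~\cite{DH} without the row and column of the cone vertex, which contain no pivot.

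\begin{theorem}[{\cite[Sections~3.2 and~3.3]{DH}}]\label{thm:DH}
Two operations $o\prec o'$ are the two ends of a bar of $\Gcal$ iff $(o,o')$ is a pivot of $D(\Gcal)$.
\end{theorem}

\paragraph{Block Krylov factorization.}
Let $M$ be an invertible matrix of order $kt$. Let $U$ and $L$ be unit upper and lower triangular Toeplitz matrices, and let $\Delta=\diag(\delta_1I_t,\dots,\delta_kI_t)$, with all free entries chosen independently and uniformly from $\Fbb$. Let $E$ be the $kt\times t$ matrix made of $k$ copies of $I_t$. Put
\[
A=\Delta UML\Delta,\qquad \Phi=[E,AE,\dots,A^{k-1}E],\qquad
\Psi=[E,A^{\mathsf T}E,\dots,(A^{\mathsf T})^{k-1}E]^{\mathsf T}.
\]
Then $\Gamma=\Psi A\Phi$ is block Hankel, with blocks $E^{\mathsf T}A^iE$ for $1\le i<2k$.

\begin{theorem}[{\cite[Sections~2--4]{EGGSV}, using \cite{KS,LCC}}]\label{thm:krylov}
With probability $1-O((kt)^2/|\Fbb|)$, the matrix $\Gamma$ is invertible. In that case
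\begin{equation}\label{eq:krylov}
M^{-1}=L\Delta\,\Phi\,\Gamma^{-1}\,\Psi\,\Delta U .
\end{equation}
Moreover, $\Gamma^{-1}=T_1T_2+T_3T_4$, where each $T_i$ is block Hankel or block Toeplitz with $t\times t$ blocks. The blocks of the $T_i$ can be computed from those of $\Gamma$ in time $\Ot(kt^{\omega+\eps})$.
\end{theorem}

\section{{\sc SparseZigzag} algorithm}

\subsection{Overview}

The algorithm has two constant parameters $\tau$ and $\lambda$ satisfying
\begin{equation}\label{eq:param}
0<\tau\le 1\le\lambda,\qquad \omega(\tau,\tau,1)<1+\lambda .
\end{equation}
They determine a batch size $s$, a window length $\ell$, and a cost per operation $\rho$:
\[
s=\lceil n^\tau\rceil,\qquad \ell=\lceil n^\lambda\rceil,\qquad \rho=n\ell/s .
\]
Note that $s\le n\le\ell$. By~\eqref{eq:param}, a matrix product with dimensions $s,s,n$ in any order costs $\Ot(n\ell)$. Since $\tau\omega\le\omega(\tau,\tau,1)$, we also have $s^{\omega+\eps}=O(n\ell)$. The steps are as follows.
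\begin{enumerate}
\item Cut $\Fcal$ into windows of $\ell$ operations each.
\item Compute the barcode of each window by divide and conquer, using sparse linear algebra.
\item Sweep over the windows, carrying one homology basis, to find the bars that are not confined to a single window.
\end{enumerate}
Section~\ref{sec:implicit} develops the linear algebra and Section~\ref{sec:adapted} the topology. Steps 2 and 3 are carried out in Sections~\ref{sec:window} and~\ref{sec:sweep}, and the parameters are chosen in Section~\ref{sec:summary}.

\subsection{Pivots of implicit matrices}\label{sec:implicit}

Throughout this subsection, $n\le N=O(\min\{\ell,m\})$.

\begin{definition}
A matrix over $\Zbb_2$ is \emph{$N$-sparse} if it has $O(N)$ rows and columns and $\Ot(N)$ nonzero entries. It is \emph{$N$-implicit} if it is given as $CM^{-1}B$, where $B$, $C$ and $M$ are $N$-sparse and $M$ is invertible.
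\end{definition}

\begin{proposition}\label{prop:closure}
Suppose that $X$ is obtained from $N$-sparse or $N$-implicit matrices by a bounded number of sums, products, inversions, concatenations and passages to submatrices. Then an $N$-implicit form of $X$ can be built in time $\Ot(N)$.
\end{proposition}

\begin{proof}
A sparse matrix is implicit, with $C=M=I$. If $X_i=C_iM_i^{-1}B_i$, then
\[
X_1+X_2=\begin{bmatrix}C_1&C_2\end{bmatrix}
\begin{bmatrix}M_1&0\\0&M_2\end{bmatrix}^{-1}
\begin{bmatrix}B_1\\B_2\end{bmatrix},\qquad
X_1X_2=\begin{bmatrix}C_1&0&0\end{bmatrix}
\begin{bmatrix}M_1&B_1&0\\0&I&C_2\\0&0&M_2\end{bmatrix}^{-1}
\begin{bmatrix}0\\0\\B_2\end{bmatrix}.
\]
If $X_1$ is invertible, then so is $\left[\begin{smallmatrix}M_1&B_1\\C_1&0\end{smallmatrix}\right]$, and the lower right block of its inverse is $X_1^{-1}$. Submatrices and concatenations are obtained by sums and by products with coordinate projections and inclusions.
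\end{proof}

\begin{proposition}\label{prop:entries}
The entries of an $N$-implicit matrix with $O(n)$ rows and columns can be computed by a Las Vegas algorithm in expected time $\Ot(N\rho)$.
\end{proposition}

\begin{proof}
Let the matrix be $CM^{-1}B$, with $h=O(n)$ columns. Pad $M$ with an identity block, and $B$ and $C$ with zeros, so that $M$ has order $ks$ with $k=\Theta(N/s)$. Apply Theorem~\ref{thm:krylov} with $t=s$. Multiplying a vector by $A$ or $A^{\mathsf T}$ costs $\Ot(N)$, because $M$ is sparse and $U,L$ are Toeplitz. The blocks of $\Gamma$ therefore cost $\Ot(N^2)$.

We apply the factors in~\eqref{eq:krylov} to $B$ from right to left. Multiplying one vector by $\Psi$, or by $\Phi$ using Horner's rule, takes $O(k)$ products with $A$, $E$ and $E^{\mathsf T}$, and so time $\Ot(kN)$. Multiplication by $T_i$ amounts to a product of an $s\times s$ and an $s\times h$ polynomial matrix of degree $O(k)$. By fast evaluation and interpolation, this takes $O(k)$ matrix products with dimensions $s,s,h$, and $\Ot(ks(s+h))$ further time. If $\mu$ denotes the cost of one such matrix product, the total time is
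\begin{equation}\label{eq:solve}
\Ot\big(N^2+ks^{\omega+\eps}+khN+k\mu\big).
\end{equation}
Each term is $\Ot(kn\ell)=\Ot(N\rho)$; for the first, note that $N^2=O(ksN)$. We check the computed value of $M^{-1}B$ by multiplying it by $M$, and start again if the attempt has failed. Finally we multiply by $C$. These two products cost $\Ot(hN)$.
\end{proof}

We cannot afford dense elimination on the resulting matrix when $N$ is close to $n$. We find its pivots in batches instead, starting with a single batch.

\begin{proposition}\label{prop:thin}
The pivots of an $N$-implicit matrix $Y$ with $O(n)$ rows and at most $s$ columns can be computed with high probability in time $\Ot(N\ell)$. If $\tau(\omega-1)<\lambda$, a Las Vegas algorithm achieves the same bound in expectation.
\end{proposition}

\begin{proof}
Suppose first that $\tau(\omega-1)<\lambda$, so that $s^{\omega-1+\eps}=O(\ell)$. For $h\le s$, the bound~\eqref{eq:solve} becomes $\Ot(N^2+Ns^{\omega-1+\eps})=\Ot(N\ell)$. We can therefore compute all entries of $Y$, and then find its pivots by Fact~\ref{fact:piv}(iv) in time $O(n\ell)$. In the general case we avoid computing all the entries.

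\emph{Factoring $Y$.} Write $Y=CM^{-1}B$ and apply Theorem~\ref{thm:krylov} with $t=1$. The matrices $\Phi$ and $\Psi$ can be written down in time $\Ot(N^2)$. Every other factor in~\eqref{eq:krylov}, including $\Gamma^{-1}$, can be multiplied with a row or column vector in time $\Ot(N)$, and so can $B$ and $C$. In time $\Ot(N^2)$ we thus obtain explicit matrices
\[
Y_1=CL\Delta\Phi,\qquad Y_2=\Gamma^{-1}\Psi\Delta UB,\qquad\text{with } Y=Y_1Y_2 .
\]
Multiplying $O(s)$ row vectors by $Y_2$ takes $O(N/n)$ products with dimensions $s,n,s$, and so time $\Ot(N\ell)$.

\emph{Counting pivot rows in intervals.} Suppose that we have disjoint intervals of rows which together contain all pivot rows of $Y$. Let $r_T$ be the number of pivot rows in the interval $T$. Suppose also that we know bounds $b_T$ with $r_T\le b_T\le|T|$ and $\sum_Tb_T\le 2s$. We show how to find all the $r_T$ in time $\Ot(N\ell)$.

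Let $S_T$ be a $b_T\times|T|$ Vandermonde matrix with distinct nodes, multiplied on the right by a random diagonal matrix. Stack the matrices $S_TY[T,:]$, in the order of the intervals, into a matrix $Y'$ with at most $2s$ rows. A product of $S_T$ with a vector costs $\Ot(|T|)$, so all the $S_TY_1[T,:]$ together cost $\Ot(nN)$. Multiplying them by $Y_2$ gives $Y'$. The pivot rows of $Y'$ then cost $\Ot(s^{\omega+\eps})$.

Let $\Scal_T$ be the span of the rows of $Y$ after $T$. Modulo $\Scal_T$, the rows of $Y[T,:]$ span a space of dimension $r_T$, with the pivot rows in $T$ as a basis. We claim that with high probability the rows of $S_TY[T,:]$ span this same space. They do so when the diagonal is the indicator vector of the pivot rows, because any $r_T$ columns of the Vandermonde matrix are independent. Hence, in coordinates on that space, some $r_T\times r_T$ minor is a nonzero polynomial of degree $r_T$ in the diagonal entries. The claim follows from the Schwartz--Zippel lemma.

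A row outside the intervals is spanned by later rows. By induction from the last interval, it follows that block $T$ and the later blocks of $Y'$ span the same space as the rows of $Y$ from the start of $T$ onwards. Thus $r_T$ is the number of pivot rows of $Y'$ in block $T$.

\emph{Locating the pivots.} Start with one interval $T$ containing all rows, and $b_T=\min\{s,|T|\}$. In each round, compute the $r_T$, discard the intervals with $r_T=0$, and halve the remaining intervals that are not singletons. Each resulting interval $T'\subseteq T$ receives the bound $\min\{r_T,|T'|\}$. These bounds sum to at most $2s$, since $\sum_Tr_T\le s$. After $O(\log n)$ rounds we know the set $R$ of pivot rows. We compute $Y[R,:]=Y_1[R,:]\,Y_2$, which has at most $s$ rows and columns, and find its pivots. They are the pivots of $Y$ by Fact~\ref{fact:piv}(i).
\end{proof}

\begin{proposition}\label{prop:pivots}
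The pivots of an $N$-implicit matrix $X$ with $O(n)$ rows and columns can be computed with high probability in time $\Ot(N\rho)$. If $\tau(\omega-1)<\lambda$, a Las Vegas algorithm achieves the same bound in expectation.
\end{proposition}

\begin{proof}
Process the columns from left to right in $O(n/s)$ batches of size at most $s$. Let $J$ be the current batch. Let $R$ and $P$ be the rows and columns of the pivots found so far, and let $\Scal$ be the span of the columns before $J$, so that $\low(\Scal)=R$. The matrix $X[R,P]$ is invertible by Fact~\ref{fact:piv}(i). By Proposition~\ref{prop:closure}, the matrix
\[
Y=X[:,J]+X[:,P]\,X[R,P]^{-1}X[R,J]
\]
is $N$-implicit. It is built directly from $X$, $R$ and $P$, so the hidden constants do not grow from one batch to the next.

Each column of $Y$ vanishes on $R$ and differs from the corresponding column of $X$ by an element of $\Scal$. For $j\in J$, let $\Ycal_j$ be the span of the columns of $Y$ up to $j$. The columns of $X$ up to $j$ span $\Scal+\Ycal_j$. The sets $R$ and $\low(\Ycal_j)$ are disjoint subsets of $\low(\Scal+\Ycal_j)$, which has at most $\dim\Scal+\dim\Ycal_j$ elements. Therefore $\low(\Scal+\Ycal_j)=R\sqcup\low(\Ycal_j)$, and the pivots of $X$ in the columns $J$ are the pivots of $Y$. Proposition~\ref{prop:thin} finds them in time $\Ot(N\ell)$. The total time is $\Ot(N\ell\cdot n/s)=\Ot(N\rho)$.
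\end{proof}

\subsection{Adapted bases}\label{sec:adapted}

Fix a filtration $\Gcal$, with complexes $K_i$, and an index $p$. A \emph{thread} is a sequence of classes $v_i\in\Hm(K_i)$ over a range of consecutive indices, such that each map induced by an inclusion sends the class at its source to the class at its target. We say that the two end classes are \emph{related}, and write $v\sim w$. Threads can be added and concatenated. We use the same notation for cycles and their classes.

For an operation $o\ge p$, define a subspace of $\Hm(K_p)$ by
\[
V_o=\begin{cases}
\{v: v\text{ is related to }0\in\Hm(K_{o+1})\}&\text{if $o$ is an insertion,}\\
\{v: v\text{ is related to some class in }\Hm(K_o)\}&\text{if $o$ is a deletion.}
\end{cases}
\]

\begin{definition}
Let $Q$ be the set of destroyers of the bars containing $p$. A basis $(v_o)_{o\in Q}$ of $\Hm(K_p)$, listed in the order $\prec$, is \emph{right-adapted} if $v_o\in V_o$ for all $o\in Q$. A basis is \emph{left-adapted} if it is right-adapted for the reversed filtration.
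\end{definition}

Reversal exchanges insertions with deletions, and creators with destroyers. A left-adapted basis is thus indexed by the creators of the bars containing $p$. Being right-adapted depends only on the part of $\Gcal$ from $K_p$ onwards, and being left-adapted only on the part up to $K_p$. We treat a basis as a row of vectors.

\begin{proposition}[cf.~\cite{CdS}]\label{prop:flags}
Let $v=(v_o)_{o\in Q}$ be right-adapted, and let $j\ge p$.
\begin{enumerate}
\item[(i)] The classes related to $0\in\Hm(K_j)$ form the span of the $v_o$ such that $o$ is an insertion and $o<j$.
\item[(ii)] The classes related to some class in $\Hm(K_j)$ form the span of the $v_o$ such that $o$ is an insertion or $o\ge j$.
\item[(iii)] The right-adapted bases are exactly the bases $vU$ with $U$ invertible and upper triangular.
\item[(iv)] If the basis $vX$ is left-adapted, then the pivots of $X$ are the pairs {\rm(}destroyer, creator{\rm)} of the bars containing $p$.
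\end{enumerate}
\end{proposition}

\begin{proof}
Fix an interval decomposition. It gives a basis $g=(g_d)_{d\in Q}$ of $\Hm(K_p)$, where $g_d$ generates the summand with destroyer $d$. Threads decompose along the summands. Within its summand, a thread starting at $g_d$ exists and is nonzero up to index $d$. It extends beyond $d$, necessarily by zeros, iff $d$ is an insertion. This proves (i) and (ii) for $g$.

By the definition of $\prec$, it follows that $V_o$ is the span of the $g_d$ with $d\preceq o$. So the right-adapted bases are the $gU$ with $U$ invertible and upper triangular, which gives (iii). The index sets in (i) and (ii) are initial segments for $\prec$, so both statements pass from $g$ to $v$.

For (iv), let $\Pi$ be the permutation matrix that matches destroyers with creators. Then $g\Pi$ is left-adapted. By (iii) and its mirror image, $v=gU$ and $vX=g\Pi U'$ with $U$ and $U'$ invertible and upper triangular. Hence $X=U^{-1}\Pi U'$, which has the same pivots as $\Pi$.
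\end{proof}

The next proposition links the topology to Section~\ref{sec:implicit}. To describe an adapted basis by one sparse system, it suffices to know which operations after $p$ are matched with each other.

\begin{proposition}\label{prop:basis}
Let $\Gcal$ have length $O(N)$, and suppose that we know the bars of $\Gcal$ whose creator is at least $p$. In time $\Ot(N)$ we can build an $N$-implicit matrix $Z$ whose columns $z_o$, $o\in Q$, are cycles of $K_p$ forming a right-adapted basis.

If moreover $c\ge p$ and all operations from $c$ onwards are deletions, we can also build an $N$-implicit matrix $W_c$, with rows indexed by $K_c$ and columns by $Q$, with the following property. Whenever $o$ is an insertion or $o\ge c$, column $o$ of $W_c$ is a cycle of $K_c$ related to $z_o$.
\end{proposition}

\begin{proof}
Replace the part of $\Gcal$ before $K_p$ by opening insertions. This changes neither the given bars nor $Q$. Separating the opening insertions from the other operations, we have
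\[
D(\Gcal)=\begin{bmatrix}\partial_{K_p}&G\\0&D'\end{bmatrix},
\]
where $\partial_{K_p}$ is the boundary matrix of $K_p$. By Theorem~\ref{thm:DH} and Fact~\ref{fact:piv}(iii), the pivots of $D'$ correspond to the given bars. We therefore know the pivot rows $R$ and the pivot columns $P$ of $D'$. The operations from $p$ onwards are partitioned into $R$, $P$ and $Q$. Define $W$ and $Z$ by
\begin{equation}\label{eq:W}
W[Q,:]=I,\qquad W[P,:]=D'[R,P]^{-1}D'[R,Q],\qquad W[R,:]=0,\qquad Z=GW .
\end{equation}
Both are $N$-implicit by Proposition~\ref{prop:closure}.

For $o\in Q$, column $o$ of $D'$ is a combination of the pivot columns preceding it. The coefficients are determined by the rows in $R$, so they are the ones in~\eqref{eq:W}. Hence column $w_o$ of $W$ satisfies $D'w_o=0$ and $\low(w_o)=o$. Extend $w_o$ by zeros at the opening insertions and write it as $(x,y)$. Then $D(\Gcal)(x,y)=(z_o,0)$, which by~\eqref{eq:D} means
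\begin{equation}\label{eq:z}
z_o=\partial x+y,\qquad\partial y=0 .
\end{equation}
In particular, $z_o$ is a cycle of $K_p$.

\emph{The $z_o$ form a basis.} From $D(\Gcal)^2=0$ we get $(D')^2=0$ and $GD'=\partial_{K_p}G$. The space $\ker D'$ has dimension $|R|+|Q|$. It contains $\im D'$, for which $\low(\im D')=R$, and it contains the $w_o$, for which $\low(w_o)=o$. So $\im D'$ and the $w_o$ span $\ker D'$. Now let $z$ be a cycle of $K_p$. The vector $w=(0,z)$ is supported on deletions and satisfies $D(\Gcal)w=(z,0)$, that is, $D'w=0$ and $Gw=z$. Therefore $z$ is a combination of the $z_o$ plus an element of $\im GD'\subseteq\im\partial_{K_p}$. As $|Q|=\dim\Hm(K_p)$, the $z_o$ form a basis.

\emph{The basis is right-adapted.} Fix $o\in Q$ and let $x,y$ be as in~\eqref{eq:z}. For $j\ge p$, write $x=x_{<j}+x_{\ge j}$ according to the operation that inserts each cell, and put
\[
z^{(j)}=z_o+\partial x_{<j}=y+\partial x_{\ge j}.
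\]
The first expression involves only cells inserted before operation $j$. The chain $\partial x_{\ge j}$ involves only cells deleted by operation $j$ or later. If the same is true of $y$, then $z^{(j)}$ is a cycle of $K_j$. Also, $z^{(j)}+z^{(j+1)}$ is either zero or the boundary of a cell inserted by operation $j$. So the $z^{(j)}$ form a thread starting at $z_o$, for as long as no cell of $y$ has been deleted.

Recall that $w_o$ is supported on operations $\preceq o$. If $o$ is an insertion, then $y=0$ and $z^{(j)}=0$ for $j>o$. If $o$ is a deletion, then all cells of $y$ are deleted by operation $o$ or later, so the thread reaches index $o$. In both cases $z_o\in V_o$.

Finally, let $c$ be as in the statement, and let $o$ be an insertion or $o\ge c$. The thread then reaches $c$, and $z^{(c)}=y$ because $x_{\ge c}=0$. So we can take for $W_c$ the rows of $W$ at the operations from $c$ onwards.
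\end{proof}

We also need a formula for the matrix $X$ of Proposition~\ref{prop:flags}(iv). Let the columns of $Z^+$ and $Z^-$ be cycles forming a right-adapted and a left-adapted basis at $p$. Let $P_0$ be the set of pivot columns of $\partial_{K_p}$, and let $T$ consist of the other simplices of $K_p$. The columns of $F=[\,Z^+\mid\partial_{K_p}[:,P_0]\,]$ form a basis of the cycle space. This space has dimension $|T|$, and no nonzero cycle is supported on $P_0$. Hence $F[T,:]$ is invertible, and $Z^-=Z^+X$ holds in homology for
\begin{equation}\label{eq:X}
X=\text{the first $|Q|$ rows of }\ F[T,:]^{-1}\,Z^-[T,:] .
\end{equation}

\subsection{Barcode of a window}\label{sec:window}

\begin{proposition}\label{prop:window}
Let $c-a\le\ell$. Given $\Fcal[a,c]$, its barcode can be computed with high probability in time $\Ot((c-a+n)\rho)$. If $\tau(\omega-1)<\lambda$, a Las Vegas algorithm achieves the same bound in expectation.
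\end{proposition}

\begin{proof}
Write $\Gcal=\Fcal[a,c]$. If $c-a\le n$, then $D(\Gcal)$ is $n$-sparse. Theorem~\ref{thm:DH} and Proposition~\ref{prop:pivots} give the barcode in time $\Ot(n\rho)$.

Otherwise, let $N=c-a$ and $p=\lfloor(a+c)/2\rfloor$. Build $\Fcal[a,p]$ and $\Fcal[p,c]$ in time $\Ot(N)$, and compute their barcodes recursively. The first agrees with $\Gcal$ up to $K_p$, and the second agrees with $\Gcal$ from $K_p$ onwards. We therefore know all bars of $\Gcal$ that do not contain $p$.

Apply Proposition~\ref{prop:basis} at $p$ to $\Gcal$ and to its reverse. This gives a right-adapted basis $Z^+$ and a left-adapted basis $Z^-$, both $N$-implicit. Compute the pivot columns $P_0$ of $\partial_{K_p}$ by Proposition~\ref{prop:pivots}. The matrix $X$ in~\eqref{eq:X} has order at most $n$, and it is $N$-implicit by Proposition~\ref{prop:closure}. Its pivots are the remaining bars by Proposition~\ref{prop:flags}(iv), and Proposition~\ref{prop:pivots} finds them in time $\Ot(N\rho)$.

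Recursive calls return only barcodes, so the hidden constants are the same at all levels. There are $O(\log m)$ levels, and every call below the root has $c-a\ge n/2$. Each level therefore costs $\Ot((c-a)\rho)$, where $a$ and $c$ refer to the root.
\end{proof}

\subsection{Joining the windows}\label{sec:sweep}

Let $\Gcal=\Fcal[a,c]$ be a window with known barcode. Proposition~\ref{prop:basis}, applied to $\Gcal$ at $a$, gives a right-adapted basis $Z^+$ and the matrix $W_c$. Applied to the reverse of $\Gcal$ at $c$, it gives a basis $Z^-=(z^-_o)$ that is left-adapted for $\Gcal$ at $c$. We call $Z^+$, $W_c$ and $Z^-$ the \emph{end matrices} of the window. Each has at most $n$ rows and columns.

\begin{proposition}\label{prop:sweep}
Suppose that we have the entries of the end matrices of $\Fcal[a,c]$, and cycles $u=(u_o)$ forming a left-adapted basis for $\Fcal$ at $a$. In deterministic time $O(n^{\omega+\eps})$, we can compute the bars of $\Fcal$ that contain $a$ but not $c$, and cycles forming a left-adapted basis for $\Fcal$ at $c$.
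\end{proposition}

\begin{proof}
For the filtration $\Fcal[0,c]$ at $a$, the basis $u$ is left-adapted and $Z^+$ is right-adapted. Evaluate~\eqref{eq:X} by dense linear algebra to get $X$ with $u=Z^+X$ in homology. By Fact~\ref{fact:piv}(iv), compute an invertible upper triangular $U$ such that the columns of $X'=XU$ have distinct values $e(o)=\low(X'[:,o])$. By Proposition~\ref{prop:flags}(iv), the bar of $\Fcal[0,c]$ with creator $o$ has destroyer $e(o)$. The bars with $e(o)<c$ are the requested bars of $\Fcal$. The set $S=\{o: e(o)\ge c\}$ consists of the creators of the bars of $\Fcal$ that contain both $a$ and $c$.

Let $u'=uU$, so that $u'=Z^+X'$ in homology. By Proposition~\ref{prop:flags}(iii), this basis is left-adapted, and it is also right-adapted when $u'_o$ is relabelled by $e(o)$. For $o\in S$, the column $X'[:,o]$ is supported on operations $\preceq e(o)$, all of which are insertions or closing deletions. Hence
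\[
u''_o=W_c\,X'[:,o]
\]
is a cycle of $K_c$ related to $u'_o$. We claim that the $u''_o$ with $o\in S$, together with the $z^-_o$ with $o\ge a$, form a left-adapted basis for $\Fcal$ at $c$.

These classes are indexed by the creators of the bars of $\Fcal$ containing $c$, so there are $\dim\Hm(K_c)$ of them. Each has the thread required by the definition. For $z^-_o$, that thread lies within the range $[a,c]$, where $\Fcal$ and $\Gcal$ agree. For $u''_o$, concatenate the thread of $u'_o$ with a thread from $u'_o$ to $u''_o$.

It remains to prove independence. Suppose that $\alpha''+\beta+\gamma=0$ in $\Hm(K_c)$. Here $\alpha''$ is a combination of the $u''_o$, while $\beta$ and $\gamma$ are combinations of the $z^-_o$ with $o\ge a$ a deletion and an insertion, respectively. Let $\alpha'\in\Hm(K_a)$ be the combination of the $u'_o$ with the same coefficients as $\alpha''$. By the mirror image of Proposition~\ref{prop:flags}(i), $\beta$ is related to $0\in\Hm(K_a)$. Therefore $\alpha'\sim\alpha''+\beta=\gamma$.

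By the mirror image of Proposition~\ref{prop:flags}(ii) in $\Gcal$, the class $\gamma$ then lies in the span of the $z^-_o$ such that $o$ is a deletion or $o<a$. So all coefficients of $\gamma$ vanish, and $\alpha'\sim0$. By Proposition~\ref{prop:flags}(i), $\alpha'$ lies in the span of the $u'_o$ such that $e(o)$ is an insertion. No such $o$ is in $S$, so all coefficients of $\alpha'$ and $\alpha''$ vanish. Finally $\beta=0$, and its coefficients vanish as well.

The computation uses a bounded number of dense operations on matrices with at most $n$ rows and columns.
\end{proof}

\subsection{Summary and running time}\label{sec:summary}

Algorithm~\ref{alg:main} puts the steps together. The destroyer of a bar lies in exactly one range $a,\dots,c-1$. Either its creator lies in the same range, or the bar contains $a$ but not $c$. Every bar is therefore reported exactly once.

\begin{algorithm}[ht]
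\caption{Computing the barcode of $\Fcal$}\label{alg:main}
\begin{algorithmic}[1]
\Procedure{SparseZigzag}{$\Fcal$}
\If{$m\le\ell$}
\State \Return the barcode of $\Fcal[0,m]=\Fcal$ \Comment{Proposition~\ref{prop:window}}
\EndIf
\State $a\gets0$; \ $u\gets$ the empty basis of $\Hm(K_0)$
\While{$a<m$}
\State $c\gets\min\{a+\ell,m\}$
\State compute the barcode of $\Fcal[a,c]$ \label{line:bar} \Comment{Proposition~\ref{prop:window}}
\State report its bars whose creator and destroyer are both in $a,\dots,c-1$
\State compute the entries of its end matrices \label{line:end} \Comment{Propositions~\ref{prop:basis} and~\ref{prop:entries}}
\State report the bars containing $a$ but not $c$, and update $u$ \label{line:join} \Comment{Proposition~\ref{prop:sweep}}
\State $a\gets c$
\EndWhile
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
Let $\Fcal$ be a simplex-wise zigzag filtration of length $m$ whose complexes have at most $n$ simplices, and fix $\eps>0$. Then $\Pers_*(\Fcal)$ can be computed
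\begin{enumerate}
\item[(a)] deterministically, in time $O(mn^{\omega-1+\eps})$;
\item[(b)] by a Las Vegas algorithm, in expected time
\[
\Ot\Big(\min\Big\{m^{\omega-\frac{(\omega-2)^2}{\omega-1}+\eps},\ \ m\,n^{\omega-1-\frac{(\omega-2)^2}{2\omega-3}+\eps}\Big\}\Big);
\]
\item[(c)] by a Monte Carlo algorithm that is correct with high probability, in time
\[
\Ot\Big(\min\Big\{m^{5-2\sqrt2+\eps},\ \ m\,n^{(17-2\sqrt{14})/8+\eps}\Big\}\Big).
\]
\end{enumerate}
Here $5-2\sqrt2<2.172$ and $(17-2\sqrt{14})/8<1.190$.
\end{theorem}

\begin{proof}
We keep the current complex in a search tree. Building a window and its matrix $D$ then takes time linear in its length, up to factors polylogarithmic in $n$.

(a) Run the algorithm with $\ell=n$, replacing the sparse routines by dense ones. Each window has length at most $3n$. Its barcode is given by Theorem~\ref{thm:DH} and its end matrices by~\eqref{eq:W}, both in time $O(n^{\omega+\eps})$. Line~\ref{line:join} has the same cost, and there are $O(m/n)$ windows.

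For (b) and (c), let $\tau$ and $\lambda$ satisfy~\eqref{eq:param}. Lines~\ref{line:bar} and~\ref{line:end} cost $\Ot((c-a+n)\rho)$. These costs sum to $\Ot(m\rho)$, since $n\le\min\{m,\ell\}$. Line~\ref{line:join} is executed $O(m/\ell)$ times. The total time is
\begin{equation}\label{eq:total}
\Ot\big(mn^{1+\lambda-\tau}+mn^{\omega-\lambda+\eps}\big),
\end{equation}
and the second term is absent if $m\le\ell$. In particular, we may always take $n=m$, which gives $\Ot(m^{2+\lambda-\tau})$. There are polynomially many randomized steps, so all of them succeed with high probability. The Monte Carlo version is stopped if it exceeds its time bound. In each case below we name a limiting value of $\lambda$, and run the algorithm with a slightly larger one.

(b) Cutting a product with dimensions $s,s,n$ into square products shows that $\omega(\tau,\tau,1)\le1+\tau(\omega-1)$. So the inequality $\lambda>\tau(\omega-1)$ implies the last condition in~\eqref{eq:param}, and it also makes every step Las Vegas. For the first bound, take $n=m$, $\tau=1/(\omega-1)$ and $\lambda=1$. Then
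\[
2+\lambda-\tau=3-\frac1{\omega-1}=\omega-\frac{(\omega-2)^2}{\omega-1}.
\]
For the second bound, take
\[
\tau=\frac{\omega-1}{2\omega-3}\le1,\qquad \lambda=\tau(\omega-1)=1+\frac{(\omega-2)^2}{2\omega-3}.
\]
Then both $1+\lambda-\tau$ and $\omega-\lambda$ equal $\omega-1-(\omega-2)^2/(2\omega-3)$.

(c) By Theorem~\ref{thm:rect}, we can use $\lambda=\tau+\tau^2/4$ whenever this is at least $1$, and we have $\omega\le9/4$. For the first bound, take $n=m$ and $\tau=2\sqrt2-2$. Then $\lambda=1$ and $2+\lambda-\tau=5-2\sqrt2$. For the second, take $\tau=\sqrt{14}/2-1$. Then $\lambda=(1+2\sqrt{14})/8>1$, and
\[
1+\lambda-\tau=\frac94-\lambda=\frac{17-2\sqrt{14}}8 .
\]
Substituting into~\eqref{eq:total} completes the proof.
\end{proof}

\begin{remark}
Only part (c) uses Theorem~\ref{thm:rect}. Parts (a) and (b) hold whatever the value of $\omega$, and better rectangular bounds can be inserted directly into~\eqref{eq:param} and~\eqref{eq:total}. The preprint~\cite{Sun} claims that $\omega=2$; we have not verified this claim and do not use it. If it is correct, part (a) gives deterministic time $O(mn^{1+\eps})$.
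\end{remark}

\section{Conclusions}

We have shown that zigzag barcodes can be computed at an amortized cost of $\Ot(n^{1.190})$ per operation, and that matrix multiplication time is not optimal for standard or zigzag persistence unless $\omega=2$. The results are asymptotic, and we have not implemented the algorithm. The following questions remain open.
\begin{itemize}
\item Can the barcode be computed in time $\Ot(mn)$? We reach $O(mn^{1+\eps})$ only if $\omega=2$. The obstacle is that each batch in Proposition~\ref{prop:pivots} needs its own Krylov factorization, at quadratic cost. Going polynomially below $mn$ when $n=\Theta(m)$ would give a subquadratic algorithm for the rank of a sparse matrix over $\Zbb_2$, by the reduction of Edelsbrunner and Parsa~\cite{EP}.
\item Our cost per operation is $n^{1.172}$ when $m=O(n)$, but $n^{1.190}$ for long filtrations. Can this gap be closed?
\item Can a deterministic algorithm beat matrix multiplication time when $n=\Theta(m)$?
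\end{itemize}

\end{document}
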